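# Stable solutions of Δ²u = f(u) are bounded up to dimension 12, and the optimal dimension for every polyharmonic operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove interior and global Hölder estimates, independent of $f$, for stable solutions of $(-\Delta)^m u=f(u)$ with $f$ nonnegative and nondecreasing. They hold for every $m\ge2$ in the optimal range of dimensions. In particular, the extremal solution of the Navier problem for $\Delta^2u=\lambda f(u)$ is bounded in every smooth bounded domain when $n\le12$. For general convex $f$ this was known when $n\le5$.

## 1. Introduction

Let $m\ge2$, $A=(-\Delta)^m$, and let $\Omega\subset\mathbb R^n$ be a bounded $C^\infty$ domain. Consider

$$Au=\lambda f(u)\ \text{ in }\Omega,\qquad u=\Delta u=\dots=\Delta^{m-1}u=0\ \text{ on }\partial\Omega, \tag{1.1}$$

where

$$f\in C^1([0,\infty)),\quad f(0)>0,\quad f'\ge0,\quad f(t)/t\to\infty\ \text{ as }t\to\infty. \tag{1.2}$$

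Let $\lambda^*$ be the supremum of the $\lambda$ for which a classical solution exists. For $0<\lambda<\lambda^*$ there is a minimal solution $u_\lambda$. The increasing limit $u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda$ is the *extremal solution*. In which dimensions is $u^*$ bounded for all $f$ and $\Omega$?

### Previous results

For $m=1$ this is a problem of Brezis and Vázquez [3]. Cabré, Figalli, Ros-Oton and Serra [4] showed that the answer is $n\le9$. For $(-\Delta)^s$ with $0<s<1$ and convex $f$, Xiao [13] recently reached the optimal dimension in the interior and in convex domains.

For $m=2$ the basic theory is due to Berchio and Gazzola [2]. The best results known to us are the following.

* For general convex $f$ and general $\Omega$, Cowan, Esposito and Ghoussoub [6] proved boundedness for $n\le5$. They reached $n\le7$ if $\liminf_{t\to\infty}ff''/(f')^2>0$. Larger ranges are known under further restrictions on this quotient [1, 6].
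* For general $f$ and radial solutions in a ball, Warnault [12] reached $n\le9$.
* For $f=e^u$, the range $n\le12$ was reached by Dávila, Dupaigne, Guerra and Montenegro [8] in the ball with clamped conditions, and by Dupaigne, Ghergu, Goubet and Warnault [9] with Navier conditions.

For $m\ge3$ we know of no optimal result for general $f$.

### New results

For $n>2m$ put

$$b=\frac n2-m,\qquad H=\prod_{j=0}^{m-1}(b+2j)^2,\qquad S=\prod_{j=0}^{m-1}(2j+2)(2b+2j).$$

Here $H$ is the Hardy–Rellich constant, and $A(-2m\log|x|)=S|x|^{-2m}$. We have

$$\frac HS=\prod_{j=0}^{m-1}\frac{\gamma_j}{2j+2},\qquad \gamma_j=\frac{(b+2j)^2}{2b+2j}=2j+\frac{b^2}{2(b+j)}. \tag{1.3}$$

This quotient increases to infinity with $b$, and it is less than $1$ for $b<4$. Let $N_m$ be the largest $n$ with $H<S$. Then

$$N_2=12,\qquad N_3=14,\qquad N_4=17.$$

A solution of (1.1) is *stable* if $\int\lambda f'(u)\phi^2\le\|(-\Delta_D)^{m/2}\phi\|_2^2$ for all $\phi$ in the domain of this power of the Dirichlet Laplacian. For $m=2$ this means $\int\lambda f'(u)\phi^2\le\int(\Delta\phi)^2$ on $H^2\cap H_0^1$.

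In Theorems 1 and 2, $f$ is any nonnegative nondecreasing $C^1$ function on an interval containing the range of $u$. The exponent $\alpha>0$ depends only on $m$ and $n$.

**Theorem 1.** *Let $n\le N_m$, and let $u\in C^{2m}(\overline\Omega)$ be a stable solution of (1.1) with $\lambda=1$. Then*
$$\|u\|_{C^\alpha(\overline\Omega)}\le C(m,\Omega)\,\|u\|_{L^1(\Omega)}.$$

**Theorem 2.** *Let $n\le N_m$. Let $u\in C^{2m}(B_1)$ solve $Au=f(u)$, and assume $\int f'(u)\phi^2\le\int\phi A\phi$ for all $\phi\in C_c^\infty(B_1)$. Then*
$$\|u\|_{C^\alpha(B_{1/2})}\le C(m,n)\,\|u\|_{L^1(B_1)}.$$

**Theorem 3.** *If $n\le N_m$, then $u^*$ is bounded, hence classical, for every $\Omega$ and every $f$ satisfying (1.2). If $n>N_m$, there is a smooth convex $f$ satisfying (1.2) whose extremal solution in $B_1$ is unbounded, and Theorems 1 and 2 fail.*

The estimates require no convexity of $f$ or $\Omega$. Theorem 2 is independent of boundary conditions. We do not treat boundary regularity under clamped conditions.

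### The idea

For our operator, $Ar^z=\mu_0(z)r^{z-2m}$ with $\mu_0$ a polynomial. For $u=r^z$, differentiating $Au=f(u)$ gives

$$f'(u)=\frac{x\cdot\nabla Au}{x\cdot\nabla u}=\frac{z-2m}{z}\,\mu_0(z)\,r^{-2m}. \tag{1.4}$$

The middle quotient still makes sense for $u=r^zY_\ell$, with $z$ complex and $Y_\ell$ a spherical harmonic. Every function is a superposition of such profiles. We write stability in a dual form that does not contain $f$ and is diagonal in these profiles. We then show that, for $n\le N_m$ and small $\operatorname{Re}z>0$, every profile violates it. The original recipe gives the counterexample for $n>N_m$.

The dual form is the Birman–Schwinger principle. The weighted radial derivative comes from [4]. Spherical harmonics, the Mellin transform and Morrey decay of $f(u)$ also appear in [13], with a different test function and for convex $f$. The use of positive and negative parts in Lemma 6.1 is in the spirit of [5].

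**Notation.** We write $F=f(u)\ge0$ and $V=f'(u)\ge0$, and $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing. A kernel and its integral operator have the same name. Constants never depend on $u$ or $f$.

In Sections 2–6 we assume $2m<n\le N_m$. Lower dimensions are recovered at the ends of Sections 4 and 6. The fundamental solution of $A$ is $\Gamma(x,y)=c_{m,n}|x-y|^{-2b}$, with $c_{m,n}>0$.

## 2. Eliminating the nonlinearity

Let $G$ be the Green operator of $A$. We use Navier conditions for Theorem 1. For Theorem 2 we use $H_0^m(B_1)$, and we may assume $u\in C^{2m}(\overline B_1)$ by shrinking the ball.

Let $w\in L^2$ and $\phi=G(Vw)$. The energy of $\phi$ is $\int Vw\phi$. By Cauchy–Schwarz and stability,
$$\int Vw\phi\le\Big(\int Vw^2\Big)^{1/2}\Big(\int Vw\phi\Big)^{1/2}.$$
Hence

$$\langle G(Vw),Vw\rangle\le\int Vw^2. \tag{2.1}$$

For a vector field $X$, acting as a derivative, $V\,Xu=XF$. Therefore

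$$\langle G(XF),XF\rangle\le\langle Xu,XF\rangle. \tag{2.2}$$

We use the fields
$$X=\eta Z,\qquad \eta=\chi|x|^{-\beta},\qquad \beta=b+\alpha,\qquad 0<\alpha<\tfrac12.$$
Here $\chi$ is a smooth cutoff equal to $1$ near the origin. The smooth field $Z$ equals $x\cdot\nabla$ near $\operatorname{supp}\chi$. If the origin is a boundary point, these formulas refer to flattening coordinates and $Z$ is tangent to the boundary. Note that $\eta\in L^2$. Put $X_0=|x|^{-\beta}x\cdot\nabla$.

Let $K$ be a symmetric kernel with $|\nabla^iK|\le C|x-y|^{2m-n-i}$ for $i\le2$. Define
$$Q_X[K](F)=\langle K(XF),XF\rangle-\langle X(KF),XF\rangle.$$
With $d=\operatorname{div}X$, integration by parts and symmetrization give

$$Q_X[K](F)=\iint(\mathcal D_XK)(x,y)\,F(x)F(y)\,dx\,dy, \tag{2.3}$$
$$\mathcal D_X=(X_x+d_x)(X_y+d_y)+\tfrac12(X_x+d_x)X_x+\tfrac12(X_y+d_y)X_y.$$

Subscripts indicate the variable. No terms arise from the boundary, since $X$ is tangent. None arise from the diagonal, since $m\ge2$, or from the origin, since $2\beta<n$.

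Set
$$D=Z_x+Z_y,\qquad \kappa=\frac{|x-y|}{|x|+|y|},\qquad [K]=\sum_{i+j\le2}\kappa^j\,|D^iZ_x^jK|.$$

**Lemma 2.1.** *We have $|\mathcal D_XK|\le C(|x|^{-2\beta}+|y|^{-2\beta})\,[K]$.*

*Proof.* Let $Y=X_x+X_y=\eta_yD+(\eta_x-\eta_y)Z_x$ and $e=\eta Z\eta$. Then
$$\mathcal D_X=\tfrac12Y^2+(d_x+\tfrac12d_y)Y+\tfrac12(d_y-d_x)\eta_xZ_x+d_xd_y,$$
$$Y^2=\eta_y^2D^2+2\eta_y(\eta_x-\eta_y)DZ_x+(\eta_x-\eta_y)^2Z_x^2+e_yD+(e_x-e_y)Z_x.$$
The functions $\eta$ and $d$ are $O(|x|^{-\beta})$, with gradients $O(|x|^{-\beta-1})$. So their increments are at most $C\kappa(|x|^{-\beta}+|y|^{-\beta})$. The same holds for $e$ with $2\beta$ in place of $\beta$. ∎

## 3. Complex power profiles

Let $Y_\ell$ be a spherical harmonic of degree $\ell$, and put $k_j=\ell+b+2j$. Iterating
$$-\Delta(r^zY_\ell)=(\ell-z)(\ell+z+n-2)r^{z-2}Y_\ell$$
gives
$$A(r^zY_\ell)=\mu_\ell(z)r^{z-2m}Y_\ell,\qquad \mu_\ell(z)=\prod_{j=0}^{m-1}\big(k_j^2-(z+b)^2\big).$$
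Following (1.4), define
$$P_\ell(z)=\frac{z-2m}{z}\mu_\ell(z),\qquad \Lambda_\ell(\xi)=\mu_\ell(-b+i\xi)=\prod_{j=0}^{m-1}(k_j^2+\xi^2).$$
Then $P_0(0)=S$ and $\Lambda_0(0)=H$. The next lemma says that $H<S$ propagates to all modes.

**Lemma 3.1.** *There are $\alpha\in(0,\frac12)$ and $c>0$ such that $T=\Lambda_\ell(\xi)/P_\ell(\alpha+i\xi)$ satisfies*
$$|T|\le1-\frac{c}{1+\xi^2}\qquad\text{for all }\ell\ge0,\ \xi\in\mathbb R.$$

*Proof.* With $\tau=\xi^2$,
$$|T|^2=\frac{\tau+\alpha^2}{\tau+(2m-\alpha)^2}\prod_{j=0}^{m-1}q(k_j),\qquad q(k)=\frac{(k^2+\tau)^2}{((k-\beta)^2+\tau)((k+\beta)^2+\tau)}.$$
Put $p=k^2-\beta^2$. Then
$$q=1+\beta^2\frac{\mathsf N}{\mathsf D},\qquad \mathsf N=2p+\beta^2-2\tau,\qquad \mathsf D=(p+\tau)^2+4\beta^2\tau.$$

*Step 1: one factor.* We claim that for $a>0$ and $k\ge\beta+a$,

$$q(k)\le\frac{\tau+R^2}{\tau+a^2},\qquad R=\frac{(a+\beta)^2}{a+2\beta}. \tag{3.1}$$

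Let $p_0=a(a+2\beta)$, $t=p-p_0\ge0$ and $\theta=(2p_0+\beta^2)/(a+2\beta)^2$. Then $\theta\ge\frac14$ and $R^2=a^2+\beta^2\theta$. So (3.1) is equivalent to the nonnegativity of
$$\begin{aligned}\theta\mathsf D-(\tau+a^2)\mathsf N={}&\big[\theta p^2-a^2(2p+\beta^2)\big]\\&+\tau\big[\theta(2p+4\beta^2)-2p-\beta^2+2a^2\big]+(\theta+2)\tau^2.\end{aligned}$$
Since $a^2(2p+\beta^2)\le a^2(2p_0+\beta^2)p/p_0=\theta p_0p$, the first bracket is at least $\theta t^2$. Since $2p_0+4\beta^2=a^2+(a+2\beta)^2$, the second equals $2(\theta-1)t+(\theta+2)a^2$. The whole expression is therefore at least
$$\theta t^2+2(\theta-1)t\tau+(\theta+2)\tau^2=(\theta-\tfrac14)(t+\tau)^2+\tfrac14(t-3\tau)^2\ge0.$$

*Step 2: all factors.* For $j\ge1$, apply (3.1) to $k_j$ with $a=2j-\alpha$. The corresponding $R$ is $R_j=\gamma_j+O(\alpha)$.

For $j=0$ and $\ell\ge1$, (3.1) with $a=\frac12$ gives $q\le C$. The identity $\mathsf D-4\tau\mathsf N=(p-3\tau)^2$ gives $\tau q\le\tau+\beta^2/4$. For $j=\ell=0$,
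$$(\tau+\alpha^2)q(b)\le\frac{(\tau+b^2)^2}{\tau+4b^2}\le\tau+\frac{b^2}4.$$
In both cases $(\tau+\alpha^2)q(k_0)\le\tau+R_0^2$, where $R_0=\gamma_0+O(\alpha)$ does not depend on $\ell$ or $\tau$. Hence

$$\log|T|^2\le\sum_{j=0}^{m-1}\log\frac{\tau+R_j^2}{\tau+(2j+2-\alpha)^2}\le\Psi(\tau)+\frac{C\alpha}{1+\tau}, \tag{3.2}$$

where
$$\Psi(\tau)=\sum_{j=0}^{m-1}\int_{2j+2}^{\gamma_j}\frac{s^2}{\tau+s^2}\,\frac{2\,ds}{s}.$$

*Step 3: reduction to $\tau=0$.* By (1.3), $\Psi(0)=2\log(H/S)<0$. Also $\gamma_j$ increases with $j$, while $\gamma_j-(2j+2)$ decreases. Let $s_0=\gamma_{j_0}$, where $j_0$ is the first index with $\gamma_j\le2j+2$.

The positively oriented intervals of integration lie to the left of $s_0$, and the negatively oriented ones lie to its right. Since $s^2/(\tau+s^2)$ is nondecreasing in $s$,
$$\Psi(\tau)\le\frac{s_0^2}{\tau+s_0^2}\Psi(0).$$
For small $\alpha$, (3.2) gives $\log|T|^2\le-c/(1+\tau)$, and the lemma follows. ∎

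We fix this $\alpha$ from now on.

**Proposition 3.2.** *Let $F$ be any bounded, compactly supported function on $\mathbb R^n$ that is $C^1$ along rays, with $ZF=x\cdot\nabla F$ bounded. Then*

$$Q_{X_0}[\Gamma](F)\ge c\,\big\langle\Gamma(|x|^{-\beta}F),|x|^{-\beta}F\big\rangle. \tag{3.3}$$

*The same holds in $\{x_n>0\}$ with $\Gamma$ replaced by $G^\flat(x,y)=\Gamma(x,y)-\Gamma(x,\bar y)$, where $\bar y=(y',-y_n)$.*

*Proof.* Expand in an orthonormal basis of spherical harmonics. For each coefficient put $\hat\psi(z)=\int_0^\infty r^{-z}\psi(r)\,dr/r$. The sums below run over the basis.

Suppose $\psi$ has compact support and $|\psi|\le C|x|^{-\beta}$. Then $r^b\Gamma\psi$ and $r^{b+2m}\psi$ decay exponentially in $|\log r|$. The equation $A\Gamma\psi=\psi$ and Plancherel's theorem in $\log r$ give

$$\langle\Gamma\psi,\psi\rangle=\frac1{2\pi}\sum\int\frac{|\hat\psi(-b-2m+i\xi)|^2}{\Lambda_\ell(\xi)}\,d\xi. \tag{3.4}$$

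Write $z=\alpha+i\xi$ and $\Phi=\hat F(z-2m)$. The transform in (3.4) is $\Phi$ for $\psi=|x|^{-\beta}F$, and $(z-2m)\Phi$ for $\psi=X_0F$.

The function $w=Z\Gamma F$ is $O(r)$ at $0$ and $O(r^{-2b})$ at infinity. It solves $Aw=(Z+2m)F$, so $\hat w(z)=z\Phi/\mu_\ell(z)$. Since $n-2\beta=2m-2\alpha$, Plancherel's theorem for $r^{-\alpha}w$ and $r^{2m-\alpha}ZF$ gives
$$\langle X_0\Gamma F,X_0F\rangle=\frac1{2\pi}\sum\int\operatorname{Re}\frac{z\,\overline{(z-2m)}}{\mu_\ell(z)}\,|\Phi|^2\,d\xi.$$
Therefore
$$Q_{X_0}[\Gamma](F)=\frac1{2\pi}\sum\int|z-2m|^2(1-\operatorname{Re}T)\frac{|\Phi|^2}{\Lambda_\ell(\xi)}\,d\xi.$$
Lemma 3.1 and (3.4) give (3.3). For the half-space, apply (3.3) to the odd extension of $F$. ∎

## 4. Proof of Theorem 2

Let $M=\|u\|_{L^\infty(B_1)}$ and $U=\|u\|_{L^1(B_1)}\le CM$. Choose smooth cutoffs with values in $[0,1]$:

* $\zeta=1$ on $B_{3/4}$, supported in $B_1$;
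* $\chi=1$ on $B_{1/4}$, supported in $B_{1/3}$;
* $\chi_1=1$ on $B_{1/8}$, supported in $B_{1/4}$.

Then $\int\zeta F=\int uA\zeta\le CU$. Put $F_1=\chi_1F$, $\sigma=\max(\beta,2\beta-1)$, and
$$J^2=\big\langle\Gamma(|x|^{-\beta}F_1),|x|^{-\beta}F_1\big\rangle,\qquad I=\int|x|^{-\sigma}\zeta F.$$
Restricting the integral defining $J^2$ to $B_r\times B_r$ gives

$$\int_{B_r}F\le CJr^{2b+\alpha}\qquad(r\le\tfrac18). \tag{4.1}$$

Since $\sigma<2b+\alpha$, it follows that $I\le\varepsilon J+C_\varepsilon U$ for every $\varepsilon>0$.

The function $u_0=u-\Gamma(\zeta F)$ is polyharmonic in $B_{3/4}$, with $L^1$ norm at most $CU$ there. Hence $\|u_0\|_{C^2(B_{1/2})}\le CU$. Also $G-\Gamma$ is smooth in $B_1\times B_1$. By (2.2) and integration by parts,
$$Q_X[\Gamma](\zeta F)\le\langle(\Gamma-G)XF,XF\rangle+\langle Xu_0,XF\rangle\le C(I^2+UI).$$

We compare this with $Q_X[\Gamma](F_1)$, which is at least $cJ^2$ by Proposition 3.2. By (2.3), the difference involves only pairs with $\max(|x|,|y|)\ge\frac18$ and $\min(|x|,|y|)\le\frac13$.

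* Where $|x-y|\ge\frac1{16}$, the kernel is smooth, and the definition of $\mathcal D_X$ gives $|\mathcal D_X\Gamma|\le C|x|^{-\sigma}|y|^{-\sigma}$. These pairs contribute at most $CI^2$.
* For the other pairs, both points lie in $B_{1/2}\setminus B_{1/16}$. Lemma 2.1 and $[\Gamma]\le C\Gamma$ give $|\mathcal D_X\Gamma|\le C\Gamma$. Since $\Gamma(\zeta F)\le CM$ in $B_{1/2}$, these pairs contribute at most $CMU$.

Thus $J^2\le C(I^2+UI+MU)$. Choosing $\varepsilon$ small gives $J^2\le CMU$.

The hypotheses are invariant under translation and dilation. Applying (4.1) in the balls $B_{1/2}(x)$ gives
$$\int_{B_r(x)}F\le C\sqrt{MU}\,r^{2b+\alpha}\qquad(x\in B_{1/2},\ r\le\tfrac1{16}).$$
Let $v=\Gamma(F\mathbf 1_{B_{1/2}})$. Summing over dyadic shells gives $|v|\le C\sqrt{MU}$ in $B_{1/2}$. For two points of $B_{1/2}$ at distance $h$, it gives
$$|v(x)-v(x')|\le C\sqrt{MU}\Big(\sum_{2^{-i}\le h}2^{-i\alpha}+h\sum_{2^{-i}>h}2^{i(1-\alpha)}\Big)\le C\sqrt{MU}\,h^\alpha.$$
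Since $u-v$ is polyharmonic in $B_{1/2}$,

$$\|u\|_{C^\alpha(B_{1/4})}\le C\sqrt{MU}. \tag{4.2}$$

To remove $M$, let $\Theta=\max(1-|x|)^n|u(x)|$, attained at $x$, and let $\rho=(1-|x|)/2$. Then (4.2), rescaled to $B_\rho(x)$, gives $|u(x)|^2\le C\Theta U\rho^{-2n}$. Hence $\Theta\le CU$. Applying (4.2) in the balls $B_{1/4}(x)$, $x\in B_{1/2}$, proves the theorem for $n>2m$.

If $n\le2m$, regard $u$ as a function of $2m+1$ variables. Stability persists: apply it on each slice and use $|\xi'|^{2m}\le|\xi|^{2m}$. ∎

## 5. The Navier Green function

In Sections 5 and 6, $\Omega$ may also be the product of a smooth bounded domain with a flat torus of large period. In that case $n$ is the total dimension.

Let $\delta$ be the distance to $\partial\Omega$. Let $G_j$ be the kernel of $(-\Delta_D)^{-j}$, so that $G=G_m$. With $r=|x-y|$, set
$$W_j(x,y)=r^{2j-n}\min\Big(1,\frac{\delta(x)}r\Big)\min\Big(1,\frac{\delta(y)}r\Big).$$

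Near $x_0\in\partial\Omega$, write $\Omega$ as $\{x_n>h(x')\}$, with $x_0=0$ and $\nabla h(0)=0$. We use the volume-preserving coordinates $(x',x_n-h(x'))$, and call them $x$ again. In these coordinates let $Z$ be $x\cdot\nabla$ times a fixed cutoff. It is a smooth field on $\overline\Omega$, tangent to $\partial\Omega$. Outside the chart, $|x|$ means the distance to $x_0$. All estimates are uniform in $x_0$.

**Lemma 5.1.**

(a) *$G_j\asymp W_j$ for $1\le j\le m$.*

(b) *For each second-order operator $B$ with smooth coefficients, $|G_1BG_1\phi|\le C_B\,G_1|\phi|$.*

(c) *$\kappa^j|D^iZ_x^jG|\le CG$ for $i+j\le3$.*

(d) *$[G-G^\flat]\le\omega(\rho)G^\flat$ on $B_\rho^+\times B_\rho^+$, where $\omega(\rho)\to0$ as $\rho\to0$.*

Part (a) is known in Euclidean domains [10]. We prove all four parts together.

*Proof. Upper bounds.* Consider second-order operators $L$ with complex $C^{10}(\overline\Omega)$ coefficients, in a small ball about $-\Delta$. By a Neumann series, the Dirichlet inverse $L^{-1}:L^p\to W^{2,p}$ is uniformly bounded and holomorphic in $L$, for any fixed finite set of exponents. Let $G_j^L$ be the kernel of $L^{-j}$. We claim that

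$$|\nabla_x^k\nabla_y^lG_j^L(x,y)|\le Cr^{2j-n-k-l}\qquad(k,l\le5). \tag{5.1}$$

Fix $1<p<n/(2m)$ and take $\phi$ supported in $B_{r/4}(y)$. By Sobolev's inequality, $v_j=L^{-j}\phi$ satisfies $\|v_j\|_{q_j}\le C\|\phi\|_p$, where $1/q_j=1/p-2j/n$. In $B_{r/2}(x)\cap\Omega$ we have $Lv_1=0$ and $Lv_j=v_{j-1}$, with zero values on $\partial\Omega$. Local elliptic estimates give
$$|\nabla^kv_j(x)|\le Cr^{2j-k-n/p}\|\phi\|_p.$$
By duality, $\nabla_x^kG_j^L(x,\cdot)$ has $L^{p'}$ norm at most $Cr^{2j-k-n/p}$ on $B_{r/4}(y)\cap\Omega$. These functions solve the same triangular Dirichlet system for the transpose of $L$. A second application of the local estimates proves (5.1).

Both $G_j^L$ and $Z_x^kG_m^L$ vanish when $x$ or $y$ lies on $\partial\Omega$. Integrating (5.1) from the boundary and using $|Z(x)|\le C|x|$, we get

$$|G_j^L|\le CW_j,\qquad \kappa^k|Z_x^kG_m^L|\le CW_m\quad(k\le3). \tag{5.2}$$

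For fixed $x\ne y$, the values $G_j^L(x,y)$ and $Z_x^kG_m^L(x,y)$ are holomorphic in $L$. Indeed, by (5.1) they are uniform limits of their mollifications in $(x,y)$. By Cauchy's inequalities, their derivatives with respect to $L$ at $-\Delta$ also satisfy (5.2).

*Lower bounds.* Take a sequence of pairs with $r=|x-y|\to0$, and dilate by $1/r$ about $x$. If the points approach the boundary, do this in flattening charts whose centres are at distance $o(1)$ from $x$.

Along a subsequence, the domains tend to $\mathbb R^n$ or to a half-space, and the operators tend to $-\Delta$. By (5.1), the rescaled kernels converge in $C^2$ locally off the diagonal, up to the boundary, and they are dominated by $C|x-y|^{2j-n}$. The limits solve the same triangular system and vanish on the boundary and at infinity. By the maximum principle they are the Riesz kernels, or their odd reflections in the half-space.

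These flat kernels are comparable to $W_j$. All the kernels vanish on the boundary in each variable, so $C^2$ convergence implies that the ratio of $G_j$ to the flat kernel tends to $1$. This proves (a) for small $r$. It also proves that

$$G/G^\flat\to1\quad\text{uniformly on }B_\rho^+\times B_\rho^+\text{ as }\rho\to0. \tag{5.3}$$

For $r$ bounded below, (a) follows from the Hopf estimate $G_j\ge c\,\delta(x)\delta(y)$.

*Proof of (b).* The derivative of $L^{-1}$ at $-\Delta$ in the direction $B$ is $-G_1BG_1$. Its kernel is therefore bounded by $CW_1\le CG_1$.

*Proof of (c).* Let $\Phi_t$ be the flow of $Z$. The pullbacks $L_t$ of $-\Delta$ by $\Phi_t$ form a smooth curve of operators, and
$$G_m^{L_t}(x,y)=G(\Phi_tx,\Phi_ty)\det\nabla\Phi_t(y).$$
Divide by the determinant, apply $Z_x^j$, and differentiate $i$ times at $t=0$. The bounds on the $L$-derivatives give $\kappa^j|D^iZ_x^jG|\le CW_m\le CG$.

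*Proof of (d).* Estimate (c) also holds for $G^\flat$, because $DG^\flat=-2bG^\flat$ and $G^\flat$ satisfies (5.1). For fixed $x,y\in B_\rho^+$ define
$$\psi(s,t)=\frac{(G-G^\flat)(e^{s+\kappa t}x,\,e^sy)}{G^\flat(x,y)},\qquad |s|,|t|\le\tfrac1{10}.$$
On this square, the values of $r$, $\kappa$ and $W_m$ at the moving pair change by bounded factors. So (c) bounds $\psi$ in $C^3$. By (5.3), $\psi\to0$ uniformly as $\rho\to0$. Interpolation gives $\psi\to0$ in $C^2$, which at $(0,0)$ is (d). ∎

## 6. Proof of Theorem 1

We may assume $u\not\equiv0$ and normalize $\|u\|_{L^1}=1$. Since $u=GF$ and $G1\asymp\delta$,
$$\int\delta F\asymp1,\qquad u\ge c\delta.$$
Let $\bar u(x)$ be the average of $u$ over $B_{\delta(x)/2}(x)$. Apply Theorem 2, and average the bound of Lemma 5.1(a) in the formula $u=G_j(-\Delta)^ju$. For $1\le j\le m$ this gives

$$u(x)\le C\bar u(x)\le C\delta(x)\int_\Omega\frac{\delta(y)\,(-\Delta)^ju(y)}{(\delta(x)+|x-y|)^{n-2j+2}}\,dy. \tag{6.1}$$

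**Lemma 6.1.** *$\int_\Omega F\le C$.*

*Proof.* Extend the inner unit normal to a smooth field $\nu$ on $\overline\Omega$. Let $\mathcal P$ denote harmonic extension from $\partial\Omega$.

By Lemma 5.1(a), the Poisson kernel at $(y,p)\in\Omega\times\partial\Omega$ is comparable to $\delta(y)|y-p|^{-n}$. So (6.1) with $j=1$ gives $\partial_\nu u(p)\ge cu(x)/\delta(x)$ whenever $|p-x|\le2\delta(x)$. This part of the boundary has harmonic measure at least $c$ from $x$. Hence
$$\mathcal P(\partial_\nu u)\ge cu/\delta.$$

Let $v_0=F$, $v_j=G_jF\ge0$, and $B=\partial_\nu\Delta-\Delta\partial_\nu$. Then
$$\partial_\nu v_j=G_1(\partial_\nu v_{j-1})+G_1BG_1v_{j-1}+\mathcal P(\partial_\nu v_j).$$
The middle term is at least $-Cv_j$ by Lemma 5.1(b), and the last term is nonnegative. Iterating, with $g=\partial_\nu F=V\partial_\nu u$, we get

$$\partial_\nu u\ge Gg+(c/\delta-C)u. \tag{6.2}$$

Write $g=g^+-g^-$, and apply (2.1) with $w=(\partial_\nu u)^-$. This gives $\langle Gg^-,g^-\rangle\le-\langle\partial_\nu u,g^-\rangle$. Inserting (6.2),
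$$\langle Gg^+,g^-\rangle+\int(c/\delta-C)\,u\,g^-\le0.$$
Fix $\varepsilon$ so that $c/\delta-C\ge c/(2\delta)$ when $\delta\le\varepsilon$. Now use $G\ge c\,\delta(x)\delta(y)$, $u\ge c\delta$, and $u\le C$ on $\{\delta>\varepsilon\}$. We obtain

$$\Big(\int\delta g^+\Big)\Big(\int\delta g^-\Big)+\int g^-\le C\int_{\{\delta>\varepsilon\}}g^-. \tag{6.3}$$

We claim that $\int g^-\le C$, and we may assume $g^-\not\equiv0$. The right side of (6.3) is at most $C\int\delta g^-$, so $\int\delta g^+\le C$. Take a cutoff $0\le\zeta\in C_c^\infty(\Omega)$ equal to $1$ on $\{\delta>\varepsilon\}$. Then
$$\int\zeta g^-=\int\zeta g^++\int F\operatorname{div}(\zeta\nu)\le C.$$
The claim follows from (6.3).

Finally, $\varphi=G_11$ satisfies $\operatorname{div}(\varphi\nu)\ge c-C\delta$ by Hopf's lemma. Hence
$$c\int F\le C\int\delta F-\int\varphi g\le C.\qquad∎$$

**Lemma 6.2.** *Let $E=\int uF$. For $x_0\in\partial\Omega$ and $r>0$,*
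$$\int_{\Omega\cap B_r(x_0)}\delta F\le C(1+E)^{1/2}\,r^{2b+1+\alpha}.$$

*Proof.* Work in the chart at $x_0$, with a fixed cutoff $\chi$ in the definition of $X$. For small $\rho$, let $F_1=\chi_1F$, where $0\le\chi_1\le1$ is smooth, equals $1$ on $B_\rho$, and is supported in $B_{2\rho}$. Define
$$J^2=\big\langle G^\flat(|x|^{-\beta}F_1),|x|^{-\beta}F_1\big\rangle,\qquad a_i=\int_{2^{-i-1}<|x|\le2^{-i}}x_n|x|^{-2b-1-\alpha}F_1.$$
On $B_r^+\times B_r^+$ we have $G^\flat\ge cr^{-2b-2}x_ny_n$. Therefore

$$\sum_ia_i^2\le CJ^2,\qquad \int_{B_r^+}x_nF_1\le CJr^{2b+1+\alpha},\qquad \int x_n|x|^{-2\beta}F_1\le CJ. \tag{6.4}$$

We also have

$$\iint|x|^{-2\beta}G^\flat(x,y)F_1(x)F_1(y)\le CJ^2. \tag{6.5}$$

Indeed, where $|x|\ge|y|/2$ we have $|x|^{-2\beta}\le C|x|^{-\beta}|y|^{-\beta}$. Where $|x|<|y|/2$ we have $G^\flat\le Cx_ny_n|y|^{-2b-2}$, so this region contributes at most
$$C\sum_{i\ge j}2^{-(1-\alpha)(i-j)}a_ia_j\le C\sum_ia_i^2.$$

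Proposition 3.2, Lemmas 2.1 and 5.1(d), and (6.5) give
$$Q_X[G](F_1)\ge\big(c-C\omega(2\rho)\big)J^2,$$
with $c$ and $C$ independent of $\rho$. Fix $\rho$ so that the right side is at least $cJ^2/2$.

On the other hand, $Q_X[G](F)\le0$ by (2.2). The difference of the two quadratic forms involves only pairs with $\max(|x|,|y|)\ge\rho$. By Lemmas 2.1 and 5.1(c), its kernel is bounded by $C(|x|^{-2\beta}+|y|^{-2\beta})G$.

Pairs with $\min(|x|,|y|)\ge\rho/2$ contribute at most $CE$. For the remaining pairs, $G\le C\delta(x)\delta(y)$. By (6.4), they contribute at most $CJ\int\delta F\le CJ$.

Thus $J^2\le C(E+J)$, so $J\le C(1+E)^{1/2}$. Now (6.4) proves the lemma for small $r$, and $\int\delta F\le C$ covers the other radii. ∎

*End of the proof.* Use (6.1) with $j=m$, and sum Lemma 6.2 over dyadic balls about the boundary point nearest to $x$. This gives
$$u(x)\le C(1+E)^{1/2}\,\delta(x)\sum_{k\ge0}\big(2^k\delta(x)\big)^{\alpha-1}\le C(1+E)^{1/2}\delta(x)^\alpha.$$
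By Lemma 6.1, $E\le C\|u\|_\infty\le C(1+E)^{1/2}$. Hence $E\le C$ and $u\le C\delta^\alpha$. Theorem 2, rescaled, now bounds the $C^\alpha$ seminorm of $u$ on each ball $B_{\delta(x)/4}(x)$ by $C$. These two bounds give $\|u\|_{C^\alpha(\overline\Omega)}\le C$.

If $n\le2m$, apply this result to $u$ on $\Omega\times\mathbb T^{2m+1-n}$. Stability persists, by expansion in eigenfunctions and the inequality $(\lambda+\lambda')^m\ge\lambda^m$ for $\lambda,\lambda'\ge0$. ∎

## 7. Proof of Theorem 3

For a classical solution with $V=\lambda f'(u)$, let $\mu$ be the largest eigenvalue of the compact operator $V^{1/2}GV^{1/2}$. Stability is equivalent to $\mu\le1$. If $\mu>0$, positivity of $G$ and Hopf's lemma give a function $\phi\asymp\delta$ with $G(V\phi)=\mu\phi$.

### Boundedness for $n\le N_m$

The minimal solution $u_\lambda$ is the limit of the iteration $v\mapsto\lambda Gf(v)$ started at $0$. It therefore lies below every $v\ge0$ with $\lambda Gf(v)\le v$.

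It is stable. Otherwise $\mu>1$, and for small $\varepsilon>0$ we have $u_\lambda-\varepsilon\phi\ge0$ and
$$\lambda Gf(u_\lambda-\varepsilon\phi)\le u_\lambda-\varepsilon\mu\phi+o(\varepsilon)G\phi\le u_\lambda-\varepsilon\phi.$$
This contradicts minimality.

Testing (1.1) with the first Dirichlet eigenfunction $\varphi_1$ of $-\Delta$ gives
$$\lambda_1^m\int u_\lambda\varphi_1=\lambda\int f(u_\lambda)\varphi_1.$$
By (1.2), this shows that $\lambda^*<\infty$ and that $\int f(u_\lambda)\delta$ stays bounded as $\lambda\uparrow\lambda^*$. So $\|u_\lambda\|_{L^1}$ stays bounded. Theorem 1, applied with $\lambda f$, gives $u^*\in C^\alpha(\overline\Omega)$. By elliptic regularity, $u^*$ is classical.

### A counterexample for $n>N_m$

We construct the solution first and read off $f$, as in [7]. See Villegas [11] for related second-order constructions.

Let $\Omega=B_1$ and $V=Sr^{-2m}$, where $r=|x|$. Since $\Lambda_\ell\ge H$, formula (3.4) gives $\langle\Gamma\psi,\psi\rangle\le H^{-1}\int|x|^{2m}\psi^2$. This extends to all $\psi\ge0$ by monotone convergence. As $0\le G\le\Gamma$ and $S\le H$,

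$$\langle G(Vw),Vw\rangle\le\int Vw^2\qquad\text{for all }w\ge0. \tag{7.1}$$

For radial $F\ge0$,
$$-(GF)'(r)=r^{1-n}\int_0^rt^{n-1}(G_{m-1}F)(t)\,dt.$$
Hence the map
$$\mathcal TF(r)=1-\int_r^1V(t)\,(GF)'(t)\,dt$$
preserves order.

We have $G_{m-1}V\le(-\Delta_{\mathbb R^n})^{1-m}V=2m(n-2)r^{-2}$. So $-(GV)'\le2m/r$, and $\mathcal TV\le1+V-S\le V$.

Next, $GV+2m\log r$ is a polynomial in $r^2$, and $-(G1)'\ge cr$. So $-(G(V+M))'\ge2m/r$ for a large constant $M$. The function $F_0=(V+M)/(S+M)$ then satisfies $F_0\le\mathcal TF_0$ and $F_0\le V$.

The iterates $\mathcal T^kF_0$ therefore increase to a fixed point $F\le V$. Put $u=GF$. Both functions are smooth on $(0,1]$, and
$$\frac{2m}{(S+M)r}\le-u'\le\frac{2m}r,\qquad F'=Vu',\qquad F(1)=1.$$
Thus $u$ maps $(0,1]$ bijectively onto $[0,\infty)$. Define
$$f=F\circ u^{-1}.$$
Then $u=Gf(u)$, $f(0)=1$ and $f'(u(r))=Sr^{-2m}$. So $f$ is smooth, strictly convex, and satisfies (1.2).

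We finish with the convexity argument of [3]. Suppose that the extremal solution for this $f$ is bounded. It is then classical and stable. Its eigenvalue $\mu$ equals $1$, since otherwise the implicit function theorem would give solutions beyond $\lambda^*$.

Multiply $u-u^*=G(f(u)-\lambda^*f(u^*))$ by $\lambda^*f'(u^*)\phi$ and integrate. By convexity,
$$\int\phi f(u)=\lambda^*\int\phi\,\big[f(u^*)+f'(u^*)(u-u^*)\big]\le\lambda^*\int\phi f(u).$$
So $\lambda^*\ge1$. The iteration at $\lambda=1$ then stays below both $u^*$ and $u$, and it converges to a bounded solution $v\le u$.

The function $w=u-v\ge0$ is not zero, and $\int Vw^2<\infty$. Strict convexity gives $w=G(f(u)-f(v))<G(Vw)$ almost everywhere. Multiplying by $Vw$ and integrating contradicts (7.1). Hence $u^*$ is unbounded.

The stable classical solutions $u_\lambda$ are radially decreasing and bounded in $L^1$, while $u_\lambda(0)\to\infty$. So Theorems 1 and 2 fail for $n>N_m$. ∎
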